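\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Robust transitivity in any center dimension]{Partial hyperbolicity and robust transitivity in any center dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

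\begin{abstract}
We prove that in a $C^1$-open and dense set of partially hyperbolic diffeomorphisms, with center of any dimension, the absence of a trapping region implies robust topological mixing. An open and dense set of the volume preserving ones remain topologically mixing under all small $C^1$-perturbations, conservative or not.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Historical context}
Let $M$ be a closed connected manifold of dimension $d$, with a smooth volume $m$. A diffeomorphism $f$ of $M$ is {\em transitive} if, given non-empty open sets $U$ and $V$, we have $f^n(U)\cap V\ne\emptyset$ for some $n\ge1$. It is {\em topologically mixing} if this happens for all large $n$. We call $f$ {\em robustly transitive}, or {\em robustly mixing}, when the property holds on a neighborhood of $f$ in $\diff^1(M)$. Even when $f$ preserves $m$, this neighborhood includes dissipative maps.

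The first robustly transitive diffeomorphisms that are not Anosov were found by M.~Shub \cite{Shub} and R.~Ma\~n\'e \cite{Mane} in the seventies. In 1996, C.~Bonatti and L.~D\'iaz \cite{BD96} obtained many more by means of blenders. Later, with E.~Pujals, they showed that robust transitivity forces a dominated splitting \cite{BDP}. The examples just mentioned are {\em partially hyperbolic}: they have a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ where $E^s\neq0$ is contracted and $E^u\neq 0$ is expanded.

There is an obvious open obstruction to transitivity. It is the presence of a {\em trapping region}, that is, an open set $U\ne\emptyset,M$ with $f(\overline U)\subset U$. Bonatti and S.~Crovisier \cite{BC} proved in 2004 that a $C^1$-generic diffeomorphism without trapping regions is transitive. F.~Abdenur and Crovisier \cite{AC} proved that it is topologically mixing. A generic statement, however, may miss every smooth map and every conservative map. This leads to the following problems.

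\begin{question}\label{q.one}
Is there an open and dense set of diffeomorphisms each of which has a trapping region or is robustly transitive?
\end{question}

\begin{question}[Abdenur--Crovisier \cite{AC}]\label{q.two}
Does topological mixing hold on an open and dense subset of the robustly transitive diffeomorphisms?
\end{question}

For partially hyperbolic diffeomorphisms with $\dim E^c=1$, Question \ref{q.two} has a positive answer by \cite{BDU,HHU}. For the same class, Question \ref{q.one} and its conservative version were settled in 2026 by Crovisier and R.~Potrie \cite{CP}. We answer both questions for all partially hyperbolic diffeomorphisms. Nothing is assumed about the dimension, integrability, bunching or subsplittings of the center bundle.

\begin{maintheorem}\label{teo.main}
Among the partially hyperbolic diffeomorphisms in $\diff^1(M)$, there is an open and dense set whose elements have a trapping region or are robustly mixing. Among the partially hyperbolic diffeomorphisms in $\diff^1_m(M)$, the robustly mixing ones form an open and dense set.
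\end{maintheorem}

The conservative statement is not a consequence of stable ergodicity. Partially hyperbolic automorphisms of Heisenberg nilmanifolds are stably ergodic, and Y.~Shi \cite{Shi} showed that they are limits of diffeomorphisms with trapping regions.

The mechanism behind Theorem \ref{teo.main} needs only one uniform bundle, and no recurrence hypothesis. From now on $\D$ denotes either $\diff^1(M)$ or $\diff^1_m(M)$. We refer to the second choice as the {\em conservative case}.

\begin{maintheorem}\label{teo.dense}
Consider the diffeomorphisms in $\D$ with a dominated splitting $TM=E\oplus E^u$, where $E^u\ne0$ is uniformly expanded. Every $f$ in an open and dense subset of them has finitely many hyperbolic periodic orbits with the following property: for all $g\in\diff^1(M)$ close to $f$, the union of the stable manifolds of their continuations is dense in $M$.
\end{maintheorem}

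\subsection{Related results}
Our starting point is the criterion for stable Bernoulliness of G.~N\'u\~nez and J.~Rodriguez Hertz \cite{NRH}. They consider the set $\Gamma(f)$ of points whose expanding leaf does not cross the stable manifold of a given periodic orbit. This set is compact and varies upper-semicontinuously, so it is robustly empty as soon as it is empty. In their work it is empty because the foliation is assumed to be minimal.

We have no minimality, and there may be no periodic point of the right index, so we work with the exceptional set instead. Once finitely many periodic orbits are well chosen, the next direction is at most weakly contracted on that set. We make it expanding by a perturbation, and repeat the argument with disks of one more dimension. When the dimensions run out, the exceptional set is empty. These perturbations cannot be made on all of $M$. We make them on a compact set, called a corridor, which eventually contains the orbit of some point of each unstable disk.

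The proof in \cite{CP} is different. It uses transversality of unstable laminations and a reduction to a one-dimensional extremal bundle, and both require $\dim E^c=1$. It also gives minimality of the strong foliations, which we do not obtain. For centers of any dimension, D.~Dolgopyat and A.~Wilkinson \cite{DW} proved the $C^1$-density of stable transitivity, and A.~Avila, Crovisier and Wilkinson \cite{ACW} that of stable ergodicity. In both cases stability refers to conservative perturbations only.

Several of our tools have antecedents. Nested unstable disks that avoid a region appear in \cite{Mane} and in the property SH of Pujals and M.~Sambarino \cite{PS}. Our way of avoiding hyperplanes is the one used in Schmidt games \cite{Sch}. The $C^0$-continuity of strong foliations is exploited in \cite{DW}. Section \ref{section.flat} does for corridors what \cite{ACW} does for horseshoes, namely linearization and diagonalization, and its linear algebra is a variant of Millionshchikov's method of rotations \cite{Mil}.

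\section{Basic concepts}
An invariant splitting over a compact invariant set is {\em dominated}, written $E\oplus_<F$, if for some $n\geq1$ we have $2\|Df^nv\|\le\|Df^nw\|$ for all unit vectors $v\in E_x$, $w\in F_x$. If $p$ is a hyperbolic periodic point, $o(p)$ is its orbit, $\ind(p)$ its unstable dimension and $p_g$ its continuation. We use the same notation for finite sets of periodic points. For a compact set $Z$ we put
$$\Lambda(g,Z)=\bigcap_{n\in\Z}g^n(Z).$$
This set is upper-semicontinuous in $g$ for the $C^0$-topology.

Let $\cO$ be the interior in $\D$ of the set of partially hyperbolic diffeomorphisms without trapping regions. In the conservative case it contains all the partially hyperbolic ones. The following statement collects known generic properties.

\begin{theorem}\label{teo.generic}
For a generic $f\in\cO$ all periodic points are hyperbolic, and:
\begin{enumerate}
\item if $\ind(p)\ge\ind(q)$, then $W^u(p)$ and $W^s(q)$ have a transverse intersection;
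\item the indices of the periodic points form an interval of integers;
\item if $i$ and $i+1$ are in this interval, there are periodic points $q,r$ of indices $i,i+1$ such that $W^s(q_g)\subset\overline{W^s(o(r_g))}$ for all $g\in\diff^1(M)$ close to $f$.
\end{enumerate}
\end{theorem}

For (1) see \cite{BC,AC}. For (2) see \cite{ABCDW}, and \cite{Cat,LSY} in the conservative case. Item (3) is the characteristic property of a blender related to $r$ and activated by $q$ \cite{BD96}. Such blenders are created in \cite{BD08,BBD}, and in \cite{HHTU} in the conservative case; see also \cite{LSY} and \cite[\S4]{NRH2}.

The next theorem is the standard consequence of the Pliss lemma and the Liao--Gan shadowing lemma \cite{Gan}. See the proof of \cite[Proposition 1.4]{Cr}.

\begin{theorem}\label{teo.closing}
Let $\mu$ be an ergodic measure of $f\in\diff^1(M)$. Suppose that $\supp\mu$ has a splitting $G\oplus_<F$, with negative exponents on $G$ and positive exponents on $F$. Then there are hyperbolic periodic points $q_n\to x\in\supp\mu$ of index $\dim F$, whose orbits lie in arbitrarily small neighborhoods of $\supp\mu$. Moreover, $W^s(q_n)$ contains a disk centered at $q_n$, of radius independent of $n$, tangent to a prescribed cone field around $G$.
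\end{theorem}

We will also need Krieger's marker lemma \cite[Lemma 10.1.8]{LM}.

\begin{lemma}\label{lemma.marker}
A subshift without periodic points of period at most $T$ has a clopen subset which every orbit visits, in the past and in the future, with gaps between $T$ and $2T$.
\end{lemma}

A continuous $GL(c,\R)$-cocycle over a subshift is {\em simple} if it has a splitting $E_c\oplus_<\dots\oplus_<E_1$ into lines. The spaces $E_1\oplus\dots\oplus E_i$ form its {\em fast flag}. We use the following standard facts (see \cite[Appendix B]{BDV} for background on domination).
\begin{itemize}
\item[(S1)] Simplicity, and uniform expansion of a space of the fast flag, persist under small perturbations of the cocycle. They also pass to subshifts contained in a small neighborhood of the given one.
\item[(S2)] Suppose there is a continuous invariant complete flag such that each successive quotient dominates the next one. Then the cocycle is simple, this is its fast flag, and $E_i$ has the exponents of the $i$-th quotient.
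\item[(S3)] The fast flag is a continuous function of the sequence of matrices at negative times.
\end{itemize}

\section{Corridor criterion}\label{section.criterion}
No genericity is needed in this section. Fix $f_0$ with a splitting $TM=E\oplus_<E^u$ as in Theorem \ref{teo.dense}, and let $c=\dim E$. Choose a smooth adapted metric \cite{Gou} and constants $\lambda>1>\kappa$ such that at every point
$$\|(Df_0|_{E^u})^{-1}\|<\lambda^{-1},\qquad \|Df_0|_E\|\,\|(Df_0|_{E^u})^{-1}\|<\kappa .$$
Let $\U_0\subset\diff^1(M)$ be a small open neighborhood of $f_0$. Its elements preserve a common thin cone field around $E^u$, and satisfy $\|Dg^{\pm1}\|<K$ for some $K\geq2$.

For $g\in\U_0$ and small $r$, let $W_r(x)=W^g_r(x)$ be the set of points of the local strong unstable leaf of $x$ at distance at most $r$ from $x$. Distances are measured in $M$. This set is a disk, $g$ expands distances on it by at least $\lambda$, and $g(W_r(x))\supset W_{\lambda r}(g(x))$. Moreover, if $g_n,g\in\U_0$, then in the Hausdorff topology
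\begin{equation}\label{eq.continuity}
g_n\stackrel{C^0}{\longrightarrow}g,\quad x_n\to x\quad\Longrightarrow\quad W_r^{g_n}(x_n)\to W^g_r(x).
\end{equation}
Indeed, the local leaves of $g_n$ and their backward iterates are graphs over $E^u$ with a uniformly small Lipschitz constant. Any limit graph has the same property for $g$. By uniqueness in the Hadamard--Perron theorem, it is the local leaf of $g$.

Fix a small $\delta>0$, an integer $\ell\geq1$ and a number $\rho$ with $2\rho\le\delta\le\lambda^\ell\rho$. A {\em plaque} is a set $W_\delta(x)$. It has {\em past $n$ in a set $C$} if its iterates by $g^{-t}$, $0\le t\le n$, lie in $C$. It {\em $\rho$-continues in $C$} if there is $y\in W_\delta(x)$ such that
$$\dist(x,y)+\rho<\delta\qquad\text{and}\qquad g^t(W_\rho(y))\subset\inte C\quad\text{for }0\le t\le\ell.$$
In that case we call $W_\delta(g^\ell(y))\subset g^\ell(W_\rho(y))$ a {\em successor} of $W_\delta(x)$. A compact set $C$ is a {\em $\rho$-corridor} for $g$ if:
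\begin{itemize}
\item[(C1)] every plaque with infinite past in $C$ $\rho$-continues in $C$;
\item[(C2)] for all $x\in M$ and $n\ge0$, there are $y\in W_\delta(x)$ and $t\ge0$ such that $W_\delta(g^t(y))$ has past $n$ in $\inte C$.
\end{itemize}

\begin{theorem}[Corridor criterion]\label{teo.criterion}
Let $f\in\U_0$, and let $C'\subset C$ be compact sets such that:
\begin{enumerate}
\item $C$ satisfies {\rm(C2)} for $f$;
\item every plaque of $f$ with infinite past in $C$ $\rho$-continues in $C'$.
\end{enumerate}
Then, for every $g\in\U_0$ that is $C^0$-close to $f$, the set $C'$ is a $\rho$-corridor for $g$ and the points $x$ with $\omega_g(x)\subset C'$ are dense in $M$.
\end{theorem}

In particular, taking $C'=C$, corridors persist under $C^0$-small perturbations inside $\U_0$.

\begin{proof}
For $n\le\infty$, let $\Gamma_n(g)$ be the set of $x$ such that $W^g_\delta(x)$ has past $n$ in $C$ but does not $\rho$-continue in $C'$. By \eqref{eq.continuity}, both conditions are closed in $(g,x)$. Hence $\limsup\Gamma_n(g_n)\subset\Gamma_\infty(f)=\emptyset$ whenever $g_n\in\U_0$ and $g_n\to f$ uniformly. So there is $n_0$ such that $\Gamma_{n_0}(g)=\emptyset$ for all $g\in\U_0$ that are $C^0$-close to $f$. By \eqref{eq.continuity} and the compactness of $M$, condition (C2) for $C$ with $n=n_0$ also holds for such $g$.

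Take $x\in M$ and $0<r\le\delta$. For some $j$ we have $g^j(W_r(x))\supset W_{2\delta}(g^j(x))$. Applying (C2) at $g^j(x)$, we find a plaque $W^0$ with past $n_0$ in $C$ that is contained in a forward iterate of $W_r(x)$. Since $\Gamma_{n_0}(g)=\emptyset$, we can take successors indefinitely. We get plaques $W^i\subset g^\ell(W^{i-1})$, $i\geq1$, with past $n_0+i\ell$ in $C$ and past $i\ell$ in $\inte C'$.

This proves (C2) for $C'$. Condition (C1) follows from $C'\subset C$ and $\Gamma_{n_0}(g)=\emptyset$. Finally, the forward orbit of a point of $\bigcap_i g^{-i\ell}(W^i)$ lies in $C'$. So $W_r(x)$ contains a point whose $\omega$-limit set is in $C'$.
\end{proof}

The next lemma provides the periodic orbits. Note that $\V$ does not depend on $a$.

\begin{lemma}\label{lemma.capture}
Let $f\in\diff^1(M)$ and let $Z$ be compact. Suppose that $\Lambda(f,Z)$ has a splitting $G\oplus_<E'\oplus_<F$, where $\dim E'=1$, $F$ is uniformly expanded and $G$ may be trivial. Then $f$ has an open neighborhood $\V\subset\diff^1(M)$ with the following property. For every $a>0$ there are an open set $N$ and a finite set $Q\subset N$ of hyperbolic periodic points such that:
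\begin{enumerate}
\item every invariant probability on $\Lambda(f,Z\setminus N)$ has exponent greater than $-a$ along $E'$;
\item given a neighborhood $V$ of $o(Q)$, let $f'\in\V$ be equal to $f$ on $V$ and sufficiently $C^0$-close to $f$. Then for all $g$ that are $C^1$-close to $f'$,
$$\omega_g(x)\subset Z\ \text{ and }\ \omega_g(x)\cap N\ne\emptyset\quad\Longrightarrow\quad x\in\overline{W^s(o(Q_g))}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take a thin, invariant, expanded cone field around $F$ on a neighborhood of $\Lambda(f,Z)$. Call {\em $F$-disk} a disk of dimension $\dim F$ and of a fixed small radius, tangent to this cone field. We choose $\V$ so that the cone field remains invariant and expanded, and $\Lambda(g,Z)$ stays near $\Lambda(f,Z)$. Then the following holds for $g\in\V$. If $\omega_g(x)\subset Z$ and $U$ is a neighborhood of $x$, then $g^n(U)$ contains an $F$-disk centered at $g^n(x)$ for all large $n$.

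Let $\mu$ be an ergodic measure on $\Lambda(f,Z)$ with negative exponent along $E'$. Theorem \ref{teo.closing} gives a small open ball $N_\mu$ centered at a point of $\supp\mu$, a periodic point $q_\mu\in N_\mu$, and a compact disk $S_\mu\subset W^s(q_\mu)$ that crosses every $F$-disk centered in $N_\mu$. In a chart these disks are graphs of small slope over complementary subspaces, and are much larger than $N_\mu$. By Brouwer's theorem, every continuous disk uniformly close to $S_\mu$ still meets all these $F$-disks.

The invariant probabilities $\nu$ on $\Lambda(f,Z)$ with $\int\log\|Df|_{E'}\|\,d\nu\le-a$ form a compact set. Each of them has an ergodic component $\mu$ as above with $\supp\mu\subset\supp\nu$, and so $\nu(N_\mu)>0$. This last condition is open in $\nu$, hence finitely many $\mu$ suffice. Let $N$ be the union of their balls and $Q$ the set of their points $q_\mu$. Then (1) holds.

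For (2), choose $j$ such that $f^j(S_\mu)$ is contained in a local stable manifold of $o(q_\mu)$ whose forward iterates lie in $\inte V$. This is also a local stable manifold for $f'$. If $g$ is $C^1$-close to $f'$, then $W^s(o(Q_g))$ contains a disk close to $f^j(S_\mu)$. Its preimage by $g^j$ is uniformly close to $S_\mu$. So $W^s(o(Q_g))$ meets every $F$-disk centered in $N$, and (2) follows from the first paragraph.
\end{proof}

\section{Flat corridors}\label{section.flat}
From now on $f_0\in\D$ is of class $C^\infty$ and all its periodic points are hyperbolic. Such maps are dense among those of Theorem \ref{teo.dense}, by the Kupka--Smale theorem and, in the conservative case, by \cite{Av,Rob}.

\subsection{Charts and constants}
For each $z\in M$ we fix a chart $(u,v)\in\R^{d-c}\times\R^c$ centered at $z$. Its derivative at $z$ sends $E^u_z$ and $E_z$ isometrically onto the two factors, and it sends $m$ to a constant multiple of Lebesgue measure. These charts are obtained by composing a finite conservative atlas with affine maps, so their derivatives are uniformly bounded.

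Every point also has coordinates none of whose differentials vanishes on $E^u$. Cover $M$ by the interiors of finitely many compact cubes in such coordinates. List all the coordinate functions as $\zeta_1,\dots,\zeta_{J-1}$, and let $M_i$ be the cube of $\zeta_i$. Note that $J>c$. For a small {\em scale} $s>0$, consider the grid
$$H_s=\bigcup_i\{x\in M_i:\zeta_i(x)\in s\Z\}.$$
After multiplying the $\zeta_i$ by a constant, we have $\|d\zeta_i|_{E^u}\|\ge2$ on $M_i$, and the components of $M\setminus H_s$ have diameter at most $s$. We enlarge $K$ so that $\|d\zeta_i\|<K$.

By comparing volumes we find $b\ge1$, depending only on $d$, with the following property. Given $n$ hyperplanes in $\R^{d-c}$, every ball of radius $r$ contains a point at distance at least $r/(bn)$ from all of them. Choose $\ell$ so large that
$$\lambda^\ell\gamma^{c+2}\ge1,\qquad\text{where}\quad\gamma=\frac1{20\,bJ(\ell+1)},$$
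and put
$$\delta=\frac{s}{10K^{\ell+1}},\qquad\rho_j=\gamma^j\delta\quad(0\le j\le c+2),\qquad\theta=\frac{\rho_{c+2}}{Ks}.$$
The numbers $\ell$, $\gamma$ and $\theta$ do not depend on $s$. Section \ref{section.criterion} applies with $\rho=\rho_j$ for $1\le j\le c+2$.

Near the center of a chart, the coordinate $u$ is $2$-bi-Lipschitz on each disk $W_{\rho_j}(y)$. Applying the definition of $b$ to the ball of radius $\rho_j/4$ around $u(y)$, we obtain:
\begin{itemize}
\item[$(*)$] Given $j\le c+1$ and at most $J(\ell+1)$ hyperplanes, there is $y'\in W_{\rho_j/2}(y)$ such that $u(W_{\rho_{j+1}}(y'))$ is at distance at least $3\rho_{j+1}$ from all of them.
\end{itemize}

A compact set $C$ is {\em flat} for $g\in\U_0$ if it is a finite disjoint union of compact {\em pieces} $P$, each within distance $s$ of a {\em center} $z_P$, with the following property. On a neighborhood of each non-empty set $P\cap g^{-1}(P')$, in the charts of $z_P$ and $z_{P'}$,
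\begin{equation}\label{eq.flat}
g(u,v)=(Au+\alpha,\,Bv+\beta),
\end{equation}
where $A,B,\alpha,\beta$ depend only on $(P,P')$. As $\U_0$ and $s$ are small, we have $\|A^{-1}\|\le1$, $\|A\|\le K$ and $\|B\|\,\|A^{-1}\|\le\kappa$.

The itineraries $(P_t)_{t\in\Z}$ of the points of $\Lambda(g,C)$ form a subshift $\Sigma(g,C)$. The matrices $B(P_t,P_{t+1})$ define the {\em vertical cocycle} over it. Over $\Lambda(g,C)$, the horizontal and vertical directions are invariant, so they are the bundles $E^u$ and $E$ of $g$.

\subsection{Creation of a flat corridor}

\begin{lemma}\label{lemma.first}
Let $T\ge1$. For every small $s$ there is $f_1\in\D$ with a flat $\rho_1$-corridor $C$ such that $\Sigma(f_1,C)$ has no periodic point of period at most $T$. Moreover, $f_1\to f_0$ in the $C^1$-topology as $s\to0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the finite set of periodic points of $f_0$ of period at most $T$. Put $H=H_s\cup\Pi$ and $C=\{x:\dist(x,H)\ge\theta s\}$. The pieces are the non-empty intersections of $C$ with the components of $M\setminus H$. They are at least $2\theta s$ apart. We choose any centers $z_P\in P$.

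{\em Flatness.} The sets
$$X(P,P')=\{x:\dist(x,P)\le\theta s/2,\ \dist(f_0(x),P')\le\theta s/2\}$$
are at least $\theta s/K$ apart. Pick a point in each non-empty one. As $s\to0$, the derivative of $f_0$ there is block diagonal up to $o(1)$. So there is a map $\psi$ of the form \eqref{eq.flat} with the same value as $f_0$ at this point, and the same derivative up to $o(1)$. In the conservative case we choose $\psi$ volume preserving. After a dilation by $1/s$, the map $\phi=f_0^{-1}\circ\psi$ tends to the identity in the $C^\infty$-topology on bounded sets, uniformly in $(P,P')$.

Join the identity to $D\phi(0)$ by $\exp(t\log D\phi(0))$. Then join $D\phi(0)$ to $\phi$ by $x\mapsto t^{-1}(\phi(tx)-\phi(0))+t\phi(0)$. This isotopy is generated by a $C^\infty$-small time-dependent vector field. Multiply the field by a bump function equal to $1$ on the $\theta s/(6K)$-neighborhood of $X(P,P')$ and supported in its $\theta s/(3K)$-neighborhood. After the dilation, this function can be taken with derivatives bounded independently of $s$. In the conservative case the field is divergence free, and we cut off a primitive of the associated $(d-1)$-form instead.

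The supports are pairwise disjoint and miss $H$. Composing $f_0$ with the resulting diffeomorphisms, we get $f_1\in\D$ equal to $\psi$ on each $X(P,P')$ and to $f_0$ on $H$. It satisfies $d_{C^1}(f_1,f_0)=o(1)$ and $d_{C^0}(f_1,f_0)=o(s)$. Thus $X(P,P')$ is a neighborhood of $P\cap f_1^{-1}(P')$, and $C$ is flat.

{\em The corridor property.} Let $W=W_\delta(x)$ be any plaque of $f_1$, parametrized by the coordinate $u$ of the chart at $x$. Let $0\le t\le\ell$, and suppose that $f_1^t(W)$ comes within $\theta s$ of $M_i$. As $s\to0$, the function $\zeta_i\circ f_1^t$ differs on $W$ by $o(s)$ from an affine function of $u$, uniformly in $x$. This affine function has gradient of norm at least $1$, and its oscillation on $W$ is at most $s/4$. Therefore the points of $W$ that $f_1^t$ sends within $\theta s$ of $M_i\cap\zeta_i^{-1}(s\Z)$ project within $2K\theta s$ of a single hyperplane.

The same is true of the points sent within $\theta s$ of $\Pi$. Indeed, only one point of $\Pi$ is involved when $s$ is small, and $f_1^t$ expands distances on $W$. In total we have at most $J(\ell+1)$ hyperplanes, and $2K\theta s<3\rho_1$. By $(*)$, $W$ $\rho_1$-continues in $C$. Theorem \ref{teo.criterion}, applied to the pair $C\subset M$, shows that $C$ is a $\rho_1$-corridor.

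{\em Periods.} Suppose that an orbit has an itinerary of period $n\le T$. Then $\dist(f_1^n(z),z)\le2s$ all along it, so it stays in a small neighborhood of $\Pi$. The maximal invariant set of $f_1$ in this neighborhood is the continuation of $\Pi$, which is $\Pi$ itself. This contradicts $\Pi\cap C=\emptyset$.
\end{proof}

\subsection{A Franks lemma for corridors}
Let $C$ be flat for $f$. The {\em cylinder} of a word $w=(P_{-n},\dots,P_0)$ is the compact set
$$Y_w=\{x:f^t(x)\in P_t\text{ for }-n\le t\le0\}.$$

\begin{lemma}\label{lemma.franks}
There are $\eps_0,K_1>0$, independent of $s$, with the following property. Let $0<\eps\le\eps_0$ and let $f\in\D$ be such that the closed $C^1$-ball of radius $K_1\eps$ around $f$ lies in $\U_0$. Let $C$ be a flat $\rho_j$-corridor for $f$, with $1\le j\le c+1$. For some $n$, assign to each word $w$ of length $n+1$ a $c\times c$ matrix $L(w)$ with $\|L(w)-I\|\le\eps$, of determinant $1$ in the conservative case.

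Then there is $f'\in\D$, arbitrarily $C^0$-close to $f$ and with $d_{C^1}(f,f')\le K_1\eps$, such that:
\begin{enumerate}
\item $f'$ has a flat $\rho_{j+1}$-corridor $C'\subset C$;
\item along an orbit in $\Lambda(f',C')$ that visits the pieces $(P_t)$ of $C$, the vertical cocycle of $f'$ is $B(P_t,P_{t+1})\,L(P_{t-n},\dots,P_t)$;
\item $f'=f$ outside a prescribed neighborhood of $\bigcup_{L(w)\ne I}Y_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the constants in $O(\eps)$ depend only on $\theta$, $\kappa$, $K$, $d$ and the bounds on the charts. For each non-empty $Y_w$ choose a compact neighborhood $R_w$, and a smooth function $\chi_w:M\to[0,1]$ equal to $1$ near $R_w$. We take the supports pairwise disjoint, within $2s$ of $z_{P_0}$, and small enough for (3). The parameter $\eta>0$ below is chosen last, as small as needed.

{\em The perturbation.} In the chart of $z_{P_0}$ put
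$$\bar u=u/s,\qquad\bar v=v/\eta,\qquad\xi=\bar v+\bar u_1\cdot(1,\dots,1)\in\R^c.$$
For $\nu\in\Z^c$, the {\em cell} $\nu$ is the part of $\supp\chi_w$ where $\xi\in\nu+[0,1]^c$. On it $\bar u$ and $\bar v-\nu$ are uniformly bounded. The term $\bar u_1$ makes the walls of the cells transverse to the horizontal direction.

Fix a bump function $\varphi$ supported in $(0,1)^c$ and equal to $1$ on $[\theta/2,1-\theta/2]^c$. On the cell $\nu$ consider the vertical vector field
$$\dot{\bar u}=0,\qquad\dot{\bar v}=X(\bar u,\bar v)=\chi_w\,\varphi(\xi-\nu)\,(\log L(w))(\bar v-\nu).$$
In the conservative case $\log L(w)$ has zero trace, and it vanishes if $c=1$. For $c\ge2$, the $(c-1)$-form in $\bar v$ associated with the linear field has a primitive that is quadratic in $\bar v-\nu$, with coefficients $O(\eps)$. In that case we multiply this primitive by $\chi_w\varphi(\xi-\nu)$, and define $X$ by its exterior derivative in $\bar v$. Let $h\in\D$ be the time-one map of the resulting field on $M$, and let $f'=f\circ h$.

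The derivatives of $\chi_w$ in $\bar v$ tend to $0$ with $\eta$. Hence $X$ and $\partial_{\bar v}X$ are $O(\eps)$. The derivative $\partial_{\bar u}X$ is bounded independently of $\eta$, and it is $O(\eps)$ where $\chi_w$ is locally equal to $1$. In the coordinates $(u,v)$ the field is $\eta X$, with partial derivatives $(\eta/s)\partial_{\bar u}X$ and $\partial_{\bar v}X$. So $d_{C^1}(f,f')=O(\eps)$ for small $\eta$, which defines $K_1$. Also, $f'\to f$ uniformly as $\eta\to0$.

{\em The new pieces.} Let $C'$ be the union of the non-empty sets
$$P_0\cap R_w\cap\{\xi\in\nu+[\theta,1-\theta]^c\},$$
each with center $z_{P_0}$. If $\eps_0$ is small, then $h(\bar u,\bar v)=(\bar u,\nu+L(w)(\bar v-\nu))$ near such a set. By compactness, the following two facts hold for small $\eta$:
\begin{itemize}
\item if $x\in P$ and $f'(x)\in P'$, then $h(x)$ is in the open set where $f$ has the form \eqref{eq.flat} for the pair $(P,P')$;
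\item if $f'^t(x)\in P_t$ for $-n\le t\le0$, then $x\in\inte R_w$ for $w=(P_{-n},\dots,P_0)$.
\end{itemize}
They show that $C'$ is flat for $f'$, and that (2) holds.

{\em The corridor property.} For small $\eta$, Theorem \ref{teo.criterion} says that $C$ is a $\rho_j$-corridor for $f'$. Take a plaque of $f'$ with infinite past in $C$, and let $\Delta=W_{\rho_j}(y)$ be given by (C1). For every $t\le\ell$, the connected set $f'^t(\Delta)$ lies in a single piece of $C$. Hence it also lies in a single set $\inte R_w$. For $t<\ell$, near $f'^t(\Delta)$ the map $f'$ reads
$$(\bar u,\bar v)\mapsto\big(A\bar u+\bar\alpha,\ B(\bar v+e(\bar u,\bar v))+\bar\beta\big),\qquad\|De\|=O(\eps).$$
It sends a plane of slope $\sigma$ over the $\bar u$-space to a plane of slope at most $\kappa\big(\sigma+O(\eps)(1+\sigma)\big)$. For fixed $\eta$, the unstable bundle of $f'$ has bounded slope in these coordinates. Iterating from the infinite past, we see that if $\eps_0$ is small then its slope is $O(\eps)$ along every $f'^t(\Delta)$, $t\le\ell$.

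For $0\le t\le\ell$, each point of $f'^t(\Delta)$ is joined to $f'^t(y)$ by a path in $f'^t(\Delta)$ of $\bar u$-length at most $1$. So, for small $\eps_0$, the function $\bar v\circ f'^t$ is within $\theta/2$ of a constant on $\Delta$. On the other hand, $\bar u\circ f'^t$ is an affine function of $\bar u$ which does not contract distances. Hence each coordinate $\xi_i\circ f'^t$ is within $\theta/2$ of an affine function of $u$, with gradient of norm at least $1/s$ and oscillation at most $1/2$ on $\Delta$.

The points of $\Delta$ where $\dist(\xi_i\circ f'^t,\Z)\le\theta$ thus project within $2\theta s<3\rho_{j+1}$ of a single hyperplane. There are $c(\ell+1)$ pairs $(i,t)$. By $(*)$ we find $y'\in W_{\rho_j/2}(y)$ such that $f'^t(W_{\rho_{j+1}}(y'))\subset\inte C'$ for $0\le t\le\ell$. So our plaque $\rho_{j+1}$-continues in $C'$. Theorem \ref{teo.criterion}, applied to $f'$ and the pair $C'\subset C$, gives (1).
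\end{proof}

\subsection{Splitting the vertical cocycle}
All flags below are complete. The distance between two flags is the least $\|R-I\|$ among the rotations $R$ taking one to the other. Given a flag $\Phi=(\Phi^i)$ and an isomorphism $A$, let $D_i(A,\Phi)$ be the norm of the induced map $\Phi^i/\Phi^{i-1}\to A\Phi^i/A\Phi^{i-1}$.

\begin{lemma}\label{lemma.flags}
For every small $\sigma>0$ there is $T_0$ with the following property. Let $\tau\ge T_0$, and let $A_0,\dots,A_{\tau-1}$ be composable isomorphisms of $c$-dimensional Euclidean spaces with $\|A_t^{\pm1}\|\le K$. Then there is a flag $\Phi_*$ such that every initial flag $\Phi_0$ extends to a sequence $\Phi_0,\dots,\Phi_\tau=\Phi_*$ with
$$\dist(A_t\Phi_t,\Phi_{t+1})\le\sigma,\qquad\prod_{t=0}^{\tau-1}\frac{D_i(A_t,\Phi_t)}{D_{i+1}(A_t,\Phi_t)}\ge\frac1{T_0}\quad(1\le i<c).$$
\end{lemma}

\begin{proof}
Call pseudo-orbit a sequence with jumps of size at most $\sigma$. We first show that any two lines have pseudo-orbits that merge within a time $T_1=T_1(K,\sigma)$. Let $x_t,y_t$ be the successive images of unit vectors spanning them. If their lines make an angle at most $\sigma$ at some time $1\le t\le T_1$, one jump is enough.

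Otherwise consider the lines spanned by $x_t+\alpha y_t$, $\alpha>0$. Since $\|\alpha y_t\|\le\|x_t+\alpha y_t\|/\sin\sigma$, there is $\sigma'>0$, depending only on $\sigma$, such that changing $\log\alpha$ by at most $\sigma'$ is an admissible jump. At time $1$ the two given lines can jump to $\alpha=\alpha_0$ and $\alpha=\alpha_0^{-1}$ respectively, where $\alpha_0=\alpha_0(K,\sigma)$. Both then reach $\alpha=1$ by time $T_1=2+|\log\alpha_0|/\sigma'$.

Two flags can also be merged in bounded time. Indeed, once their first $i$ subspaces agree, we apply the above in the quotient by the $i$-th subspace, and realize the jumps by rotations of its orthogonal complement. Now let every flag jump at time $1$ into a $\sigma$-dense set of bounded cardinality, and merge the elements of this set one after another. In this way all the pseudo-orbits coincide at a time $T_2=T_2(K,\sigma,c)$.

Let $G=A_{\tau-1}\cdots A_{T_2+1}$. Let $g_1\ge\dots\ge g_c$ be its singular values and $e_1,\dots,e_c$ its right singular vectors. By compactness there is $\beta=\beta(\sigma,c)>0$ such that every flag is within $\sigma$ of a flag $\Phi$ with the following property: for each $i$, the orthogonal projection of $\Phi^i$ onto $\langle e_1,\dots,e_i\rangle$ has Jacobian at least $\beta$. We jump to such a flag at time $T_2+1$, and follow its true orbit to $\Phi_*=G\Phi$.

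The Jacobian of $G$ on $\Phi^i$ lies between $\beta g_1\cdots g_i$ and $g_1\cdots g_i$. Hence $\beta g_i\le D_i(G,\Phi)\le g_i/\beta$. The products in the statement are therefore at least $\beta^2K^{-2(T_2+1)}$.
\end{proof}

\begin{proposition}\label{prop.simple}
Every neighborhood of $f_0$ in $\D$ contains a diffeomorphism which has, at some scale $s$, a flat $\rho_2$-corridor with simple vertical cocycle.
\end{proposition}

\begin{proof}
Take $\eps\le\eps_0$ such that the $2K_1\eps$-ball around $f_0$ lies in $\U_0$, and its intersection with $\D$ lies in the given neighborhood. Let $T_0$ be given by Lemma \ref{lemma.flags} for $\sigma=\eps/4$. Choose $a>0$ with $e^{ca}-1\le\eps/4$, and then $T\ge T_0$ with $e^{aT}\ge4T_0$. Finally, take $f_1$ and $C$ from Lemma \ref{lemma.first}, with $s$ small.

Lemma \ref{lemma.marker} cuts each itinerary $(P_t)\in\Sigma(f_1,C)$ into blocks of lengths between $T$ and $2T$. After shifting the clopen set, we may assume that the cuts in $[t-4T,t+2T]$ are determined by finitely many symbols $P_{t'}$ with $t'\le t$. Write $B_t=B(P_t,P_{t+1})$. We identify the fibers of $E$ at nearby points by isometries close to the identity, and $E_{z_P}$ with $\R^c$ by the chart.

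Consider a block $[t_0,t_0+\tau]$ and put $z=z_{P_{t_0}}$. For $0\le t\le\tau$, the point $f_0^t(z)$ is $o(1)$-close to the center of $P_{t_0+t}$ as $s\to0$. So $A_t=Df_0|_{E_{f_0^t(z)}}$ is $o(1)$-close to $B_{t_0+t}$. Apply Lemma \ref{lemma.flags} to the maps $A_t$. The terminal flag depends only on $(z,\tau)$, and we use the terminal flag of the previous block as the initial flag.

We obtain flags $\Phi_t$ in $\R^c$, $t\in\Z$, given by a fixed function of finitely many symbols $P_{t'}$, $t'\le t$. For small $s$ we have $\dist(B_{t-1}\Phi_{t-1},\Phi_t)\le2\sigma$. Moreover, the product of the ratios $D_i(B_t,\Phi_t)/D_{i+1}(B_t,\Phi_t)$ over $t_0\le t<t_0+\tau$ is at least $1/(2T_0)$.

Let $R_t$ be a rotation taking $B_{t-1}\Phi_{t-1}$ to $\Phi_t$, with $\|R_t-I\|\le2\sigma$. Let $S_t$ be diagonal in an orthonormal basis adapted to $\Phi_t$, with entries $e^{a((c+1)/2-i)}$. Then $L_t=S_tR_t$ has determinant $1$, satisfies $\|L_t-I\|\le\eps$, and has the form $L(P_{t-n},\dots,P_t)$ for some $n$. We put $L=I$ on the words that do not occur.

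The cocycle $B_tL_t$ preserves the flag field $B_{t-1}\Phi_{t-1}$. Over each block, the $i$-th quotient gains on the next one a factor of at least $e^{aT}/(2T_0)\ge2$. By (S2) this cocycle is simple over $\Sigma(f_1,C)$. Now apply Lemma \ref{lemma.franks}. The new map is arbitrarily $C^0$-close to $f_1$, so its itineraries in $C$ lie in a small neighborhood of $\Sigma(f_1,C)$. By (S1) its vertical cocycle is simple.
\end{proof}

\section{Proof of Theorem \ref{teo.dense}}
The conclusion is an open property. So it is enough to obtain it for some $f\in\U\cap\D$, where $\U\subset\U_0$ is an arbitrary open neighborhood of $f_0$. We fix the scale $s$ given by Proposition \ref{prop.simple} for $\U$.

We claim that for each $k=0,\dots,c$ there are $f\in\U\cap\D$, a flat $\rho_{k+2}$-corridor $C$ with simple vertical cocycle, a compact set $Z\subset C$ and a finite set $Q$ of hyperbolic periodic points such that:
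\begin{itemize}
\item[(i)] $F_k=E_k\oplus\dots\oplus E_1\oplus E^u$ is uniformly expanded over $\Lambda(f,Z)$;
\item[(ii)] for all $g\in\diff^1(M)$ close to $f$, if $\omega_g(x)\subset C$ and $x\notin\overline{W^s(o(Q_g))}$, then $\omega_g(x)\subset Z$.
\end{itemize}
For $k=0$ this is Proposition \ref{prop.simple}, with $Z=C$ and $Q=\emptyset$. Suppose that the claim holds for $k$. There are two cases.

\begin{case} $k<c$. We prove the claim for $k+1$.

Let $\V\subset\U$ be an open neighborhood of $f$ on which (ii) holds, and which is as in Lemma \ref{lemma.capture} for $E'=E_{k+1}$ and $F=F_k$. Take $\eps\le\eps_0$ such that the closed $K_1\eps$-ball around $f$ lies in $\V$. By (S1) we may also assume that every continuous cocycle $BL$ with $\|L-I\|\le\eps$ is simple over $\Sigma(f,C)$.

Take $0<a<(\log\lambda)/c$ with $e^{2a}-1\le\eps$. We choose $a$ so small that the quotients of the fast flag still dominate each other after multiplication by factors in $[e^{-2a},e^{2a}]$. Let $N$ and $Q'$ be given by Lemma \ref{lemma.capture}, and put
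$$\Gamma=\Lambda(f,Z\setminus N).$$
We will expand $E_{k+1}$ on $\Gamma$ without changing $f$ near $o(Q')$.

We first check that, for large $n$, no cylinder of length $n+1$ meets both $\Gamma$ and $o(Q')$. Otherwise, by compactness, some $x\in\Gamma$ has the same backward itinerary as some $q\in o(Q')$. Let $\pi$ be the period of $q$. By \eqref{eq.flat}, the points $f^{-j\pi}(x)$, $j\geq0$, form a bounded orbit of an affine map that fixes $q$ and has linear part $Df^{-\pi}(q)$. This linear part is hyperbolic, so they converge to $q$. Since $N$ is open and meets $o(q)$, the orbit of $x$ enters $N$. This contradicts $x\in\Gamma$.

Let $w$ be a word of length $n+1$. If $Y_w\cap\Gamma=\emptyset$, put $L(w)=I$. Otherwise choose a point of $Y_w\cap\Gamma$, and an orthonormal basis of $\R^c$ adapted to the fast flag at that point. Let $L(w)$ be diagonal in this basis, with $(k+1)$-th entry $e^{2a}$. The other entries are $1$, except that in the conservative case the last one is $e^{-2a}$.

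There is no conflict in the conservative case when $k+1=c$. Indeed, the exponents of any invariant measure add up to zero, so the exponent of $E_c$ is at most $-(\log\lambda)/c<-a$. By Lemma \ref{lemma.capture}(1), $\Gamma$ is then empty.

By (S3), as $n\to\infty$ the function $L$ converges uniformly, on the itineraries of $\Gamma$, to a function $L_\infty$ that preserves the fast flag. By (S2) and Lemma \ref{lemma.capture}(1), the $(k+1)$-th exponent of $BL_\infty$ is greater than $a$ for every invariant measure on these itineraries. So $BL_\infty$ uniformly expands the $(k+1)$-th space of its fast flag. By (S1), we can fix $n$ such that the same holds for $BL$ over the itineraries of $\Gamma$.

Lemma \ref{lemma.franks} gives $f'\in\V\cap\D$ with a flat $\rho_{k+3}$-corridor $C'\subset C$. This map equals $f$ on a fixed neighborhood of $o(Q')$, and it is as $C^0$-close to $f$ as we wish. Put $Z'=C'\cap(Z\setminus N)$. The itineraries in $C$ of $\Lambda(f',C')$ lie near $\Sigma(f,C)$, and those of $\Lambda(f',Z')$ lie near the itineraries of $\Gamma$. By (S1), the vertical cocycle of $f'$ is simple, and (i) holds for $k+1$.

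Now let $g\in\V$ be close to $f'$. Suppose that $\omega_g(x)\subset C'$ and that $x$ is not in the closure of $W^s(o(Q_g\cup Q'_g))$. By (ii) we have $\omega_g(x)\subset Z$. By Lemma \ref{lemma.capture}(2) we have $\omega_g(x)\cap N=\emptyset$. Hence $\omega_g(x)\subset Z'$. So the claim holds for $k+1$, with $f'$, $C'$, $Z'$ and $Q_{f'}\cup Q'$.
\end{case}

\begin{case} $k=c$. We finish the proof.

By (i) the whole tangent bundle is expanded over $\Lambda(f,Z)$. So this set is a finite, possibly empty, union of repelling periodic orbits. We add them to $Q$. For $g$ close to $f$, the set $\Lambda(g,Z)$ is contained in their continuations. A point whose $\omega$-limit set lies in these repelling orbits belongs to one of them.

By (ii), every $x$ with $\omega_g(x)\subset C$ therefore lies in $\overline{W^s(o(Q_g))}$. By Theorem \ref{teo.criterion} these points are dense in $M$. So $W^s(o(Q_g))$ is dense. \qed
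\end{case}

\section{Proof of Theorem \ref{teo.main}}
Having a trapping region and being robustly mixing are open conditions. The diffeomorphisms with a trapping region, together with $\cO$, are dense among the partially hyperbolic ones. So both statements follow if we show that a generic $f\in\cO$ is robustly mixing. We may assume that $f$ and $f^{-1}$ satisfy Theorems \ref{teo.dense} and \ref{teo.generic}.

Fix a periodic point $p$. Let $Q$ be a finite invariant set of periodic points that contains $p$, the orbits given by Theorem \ref{teo.dense}, and the points given by Theorem \ref{teo.generic}(3) for each pair of consecutive indices. Let $g\in\diff^1(M)$ be close to $f$, and write $S(q)=\overline{W^s(q_g)}$ for $q\in Q$.

The transverse intersections given by Theorem \ref{teo.generic}(1) for pairs of points of $Q$ persist for $g$. By the inclination lemma, $S(q)\subset S(q')$ whenever $\ind(q)\ge\ind(q')$. So $S(q)$ depends only on $i=\ind(q)$. Calling it $S_i$, we have $S_{i+1}\subset S_i$. Theorem \ref{teo.generic}(3) gives the reverse inclusion. Since the indices form an interval, all the sets $S(q)$ coincide. Their union is $M$ by Theorem \ref{teo.dense}, so $W^s(p_g)$ is dense. The same argument for $f^{-1}$ shows that $W^u(p_g)$ is dense.

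Let $U$ and $V$ be non-empty open sets, and let $\pi$ be the period of $p$. For each $0\le r<\pi$, the set $g^r(U)$ meets $W^s(p_g)$, and $V$ meets $W^u(p_g)$. By the inclination lemma, $g^{r+j\pi}(U)\cap V\ne\emptyset$ for all large $j$. Hence $g$ is topologically mixing. \qed

\end{document}
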